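\documentclass[a4paper,11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\K}{\mathcal K}
\newcommand{\W}{\mathcal W}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\title[The Benjamin--Ono hierarchy without decay]{An Explicit Formula for the Benjamin--Ono Hierarchy without Decay, with Sharp Well-Posedness and Bounded Traveling Waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
G\'erard and He obtained an explicit formula for the flow of order $n+1$ of the Benjamin--Ono hierarchy with data in $H^s(\R)$, $s>n+\frac12$. For every $n$, we extend this formula to a Banach space of rough, non-decaying data, on which we prove global well-posedness. The result covers $C^r_b(\R)$ for $r>\frac{n-1}2$ and $L^p(\R)$ for $1<p<\frac{2n}{n-1}$, and the exponents $\frac{n-1}2$ and $\frac{2n}{n-1}$ are optimal. We also classify all smooth bounded traveling waves of every flow.
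\end{abstract}

\maketitle

\section{Introduction}
The Benjamin--Ono (BO) equation $\partial_tu=\partial_x(|D|u-u^2)$ describes long internal waves in deep water. It has a Lax operator $L_u=D-T_u$, acting on the Hardy space, and it is the case $n=1$ of the BO hierarchy
\begin{equation}\label{BOn}
\partial_tu=\partial_x\nabla E_n(u),\qquad E_n(u)=\la L_u^n\Pi u,\Pi u\ra .
\end{equation}

For $n=1$, Killip, Laurens and Vi\c san \cite{KLV} proved global well-posedness in $H^s(\R)$ for $s>-\frac12$. G\'erard \cite{Ge} found an explicit formula for the solution, which was extended to $L^2(\R)$ by Chen \cite{Ch} and to $H^s(\R)$, $s>-\frac12$, by Pan and Tian \cite{PT}. For non-decaying data, after local results such as \cite{Jo}, Wang \cite{Wg} recently constructed unique global solutions for data in $C_b^\infty$ and in $W^{6,\infty}$.

Less is known for $n\ge2$. The third order equation was studied in $L^2(\R)$ by Wan \cite{Wn} and on the torus by Gassot \cite{Ga}. An explicit formula for the flows of the generating function is given in \cite{KLV}. G\'erard and He \cite{GH} proved that solutions of \eqref{BOn} in $C(\R,H^s(\R))$, $s>n+\frac12$, satisfy
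\begin{equation}\label{GH}
\Pi u(t,z)=\frac1{2i\pi}I_+\big[(X^*-(n+1)tL_{u_0}^n-z)^{-1}\Pi u_0\big],\qquad \im z>0,
\end{equation}
and deduced that the nonzero traveling waves in this class are solitons.

This paper has three aims. We remove the decay assumption from \eqref{GH} and lower the regularity, constructing the global flow at the same time. We show that the resulting thresholds are optimal. Finally, we classify traveling waves without any decay assumption. The proofs apply to all $n\ge1$, but our concern is with the higher flows.

\subsection{Notation}
The integer $n\geq1$ is fixed, $\psi(\lambda)=(n+1)\lambda^n$, and all potentials $u$ are real. We write $\la f,g\ra=\int f\bar g$, $\|f\|=\|f\|_{L^2}$, $\hat f(\xi)=\int e^{-ix\xi}f\,dx$, $D=-i\partial_x$ and $H^\infty=\bigcap_rH^r(\R)$. The space $C_b^\infty$ consists of the functions that are bounded together with all their derivatives, and $H^r_{\rm ul}$ is the uniformly local Sobolev space.

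Let $\Pi$ be the orthogonal projector onto the Hardy space $L^2_+$ of the upper half-plane $\C_+$, and let $T_bf=\Pi(bf)$. On $\Dom X^*=\{f\in L^2_+:\hat f\in H^1(0,\infty)\}$ we set $\widehat{X^*f}=i\hat f'$ and $I_+f=\hat f(0^+)$. Then $xf=X^*f+\frac i{2\pi}I_+f$ and
\begin{equation}\label{green}
i\la X^*f,g\ra-i\la f,X^*g\ra=\tfrac1{2\pi}I_+f\,\overline{I_+g}.
\end{equation}
Throughout, $y=\im z$. The normalized reproducing kernel
$$k_z(x)=\sqrt{\frac y\pi}\,\frac i{x-\bar z},\qquad z\in\C_+,$$
satisfies $X^*k_z=\bar zk_z$, $I_+k_z=2\sqrt{\pi y}$ and $\la f,k_z\ra=2\sqrt{\pi y}f(z)$. Since $|k_z|^2$ is the Poisson kernel, the harmonic extension of $u$ is
\begin{equation}\label{poisson}
u(z)=\la T_uk_z,k_z\ra=\frac1{2y}-\la L_uk_z,k_z\ra .
\end{equation}

Let $u=\sum_Nu_N$, $u_N=\Delta_Nu$, $N=1,2,4,\dots$, be a Littlewood--Paley decomposition with real even symbols supported in $N/2\le|\xi|\le2N$ (in $|\xi|\le2$ for $N=1$). A wave of frequency $N$ travels a distance of order $N^n$ in unit time. We therefore define the Banach space $Y_n^s$ of real tempered distributions by
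$$\|u\|_{Y^s_n}^2=\sum_NN^{2s}[u]_N^2,\qquad [u]_N=\sup_{|I|=N^n}\|u_N\|_{L^2(I)},$$
where $I$ runs over intervals.

\subsection{The explicit formula}
The meaning of \eqref{BOn} for $u\in C_b^\infty$ is explained in Section \ref{lax}, where $L_u$ is also defined, as a quadratic form, for $u\in Y^s_n$.

\begin{theorem}\label{main}
Let $n\ge1$ and $s>-\frac12$.
\begin{enumerate}
\item For every $u_0\in C_b^\infty$, equation \eqref{BOn} has a unique solution $u(t)=S(t)u_0$ in $C^1(\R,C_b^\infty)$ with $u(0)=u_0$.
\item The maps $S(t)$ extend uniquely to a group on $Y^s_n$ such that $(t,u_0)\mapsto S(t)u_0$ is continuous. On bounded subsets of $\R\times Y_n^s$ this map is bounded, and it is also continuous for the topology of $\mathcal S'$.
\item For every $u_0\in Y^s_n$ and $t\in\R$, the limit
\begin{equation}\label{Omega}
\Omega_tf(z)=\lim_{R\to\infty}\frac1{2i\pi}I_+\Big[\big(X^*-(n+1)t\min(L_{u_0},R)^n-z\big)^{-1}f\Big],\quad z\in\C_+,
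\end{equation}
exists and defines a unitary operator on $L^2_+$. The solution $u(t)=S(t)u_0$ satisfies $L_{u(t)}=\Omega_tL_{u_0}\Omega_t^*$, and its harmonic extension is
\begin{equation}\label{formula}
u(t,z)=\frac1{2\im z}-\la L_{u_0}\Omega_t^*k_z,\Omega_t^*k_z\ra .
\end{equation}
If $u_0\in L^2(\R)$, then $\Pi u(t)=\Omega_t\Pi u_0$.
\end{enumerate}
\end{theorem}

\begin{remark}
The space $Y_n^s$ contains $H^s(\R)$. It also contains $C_b^r$ and $H^r_{\rm ul}$ for $r>s+\frac n2$, and $L^p$ for $p\ge2$ and $s<-n(\frac12-\frac1p)$. Thus the theorem applies to all data in $C_b^r$ or $H^r_{\rm ul}$ with $r>\frac{n-1}2$. Using Sobolev embedding for $p<2$, it applies to all data in $L^p$ with $1<p<\frac{2n}{n-1}$. As in \cite{KLV}, rough solutions are limits of smooth ones, and we do not claim unconditional uniqueness for them.
\end{remark}

\begin{remark}
If $f=(X^*-t\psi(L_{u_0})-z)h$ with $h\in\Dom X^*\cap\Dom L_{u_0}^n$, then the limit \eqref{Omega} equals $\frac1{2i\pi}I_+h$, because the functionals in \eqref{Omega} are bounded uniformly in $R$. The last assertion of the theorem is therefore \eqref{GH} for $L^2$ data. Without decay, $\Pi u_0$ is not defined, and \eqref{formula} takes the place of \eqref{GH}.
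\end{remark}

\begin{remark}
For decaying data, the operator $\Omega_t$ appears in \cite{GH}, and in \cite{BKV} for $n=1$. For smooth non-decaying BO solutions, Wang \cite{Wg} estimates powers of the Lax operator on reproducing kernels. We also test against these kernels, but at our regularity they need not belong to $\Dom L_{u_0}^n$. Instead we use a rank one identity (Lemma \ref{rank}), which lets us treat each frequency $N$ at its own height $\im z=N^n$.
\end{remark}

\subsection{Optimality}
\begin{theorem}\label{sharp}
Let $Z$ be one of the spaces $C_b^{(n-1)/2}$, $H_{\rm ul}^{(n-1)/2}$, $L^{2n/(n-1)}$, or $H^s(\R)$ with $s<-\frac12$. There is a Schwartz function $\varphi\ge0$ such that every ball of $Z$ centered at $0$ contains a $Z$-convergent sequence $v_j\in C_c^\infty$ with
$$\int_\R\varphi\,S(1)v_j\,dx\longrightarrow-\infty .$$
Moreover, there is a sequence $q_j\in C_c^\infty$, bounded in $H^{-1/2}(\R)$, such that $q_j\to0$ and $S(1)q_j\not\to0$ in $\mathcal S'$. In particular, Theorem \ref{main}(2) fails for every $s\le-\frac12$.
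\end{theorem}

\subsection{Classification of traveling waves}
Write $h[a,b]=\frac{h(b)-h(a)}{b-a}$ and $h[a,a]=h'(a)$. Given $\nu\ge0$ and real numbers
$$a_1\le b_1<a_2\le b_2<\dots<a_\nu\le b_\nu<a_0,\qquad x_1,\dots,x_\nu,$$
put $d(\lambda)=(a_0-\lambda)\prod_{j=1}^\nu(\lambda-a_j)(\lambda-b_j)$. The polynomial $d_j=d/((\lambda-a_j)(\lambda-b_j))$ is positive on $[a_j,b_j]$. We shall see that for $\im z\ge0$ there is exactly one polynomial $p=p_z=\lambda^\nu-\varsigma(z)\lambda^{\nu-1}+\cdots$ satisfying the linear conditions
\begin{equation}\label{BA}
\big(e^{-i\lambda(z-x_j)}d_j(\lambda)^{-1/2}p(\lambda)\big)[a_j,b_j]=0,\qquad1\le j\le\nu .
\end{equation}
We call
\begin{equation}\label{profile}
u(x)=2\re\varsigma(x)-a_0-\sum_{j=1}^\nu(a_j+b_j)
\end{equation}
a \emph{$\nu$-phase profile}. These are the multiphase profiles of \cite{SI,DK}, where we allow a phase to degenerate into a soliton ($a_j=b_j$).

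\begin{theorem}\label{tw}
Let $u\in C_b^\infty$ and $c\in\R$. Then $u(x-ct)$ solves \eqref{BOn} if and only if $u$ is a $\nu$-phase profile with
\begin{equation}\label{speed}
c=-\big(a_j^n+a_j^{n-1}b_j+\dots+b_j^n\big),\qquad1\le j\le\nu .
\end{equation}
This forces $\nu\le1$ if $n$ is odd and $\nu\le2$ if $n$ is even.
\end{theorem}

\begin{remark}
For odd $n$ the list consists of constants, solitons on a constant background, and one-phase periodic waves. For $n=1$ this is the theorem of Amick and Toland \cite{AT}. For even $n$ there are also two-phase waves, solitons carried by a periodic wave, and pairs of solitons on a negative constant background. The periodic case with $n=2$ is due to Gassot \cite{Ga}. The solitons of \cite{GH} correspond to $\nu=1$, $a_1=b_1$, $a_0=0$.
\end{remark}

\subsection{Structure of the paper}
Section \ref{lax} extends the Lax structure to non-decaying potentials. Theorems \ref{main}, \ref{sharp} and \ref{tw} are proved in Sections \ref{proof}, \ref{opt} and \ref{class}. The Appendix constructs smooth decaying solutions.

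\section{The Lax operator}\label{lax}
\subsection{Smooth potentials}
We recall some identities from \cite{Su} and \cite[Sections 2--3]{GH}. For $u\in H^\infty$ and $\kappa$ large, let $W=1+(L_u+\kappa)^{-1}\Pi u$ and $\omega=|W|^2$. The gradient of $\mathcal H_\kappa=\la(L_u+\kappa)^{-1}\Pi u,\Pi u\ra$ is $\omega-1$, and as $\kappa\to\infty$,
\begin{equation}\label{expansion}
\omega\sim1+\sum_{j\ge0}(-1)^j\kappa^{-j-1}\nabla E_j(u).
\end{equation}
With $v_j=L_u^j\Pi u$, the coefficient of $(-1)^n\kappa^{-n-1}$ in $iT_WT_{\overline W}$ is
$$B_u=i\Big(T_{v_n}+T_{\overline{v_n}}-\sum_{j=0}^{n-1}T_{v_j}T_{\overline{v_{n-1-j}}}\Big).$$
Set $P_u=B_u+iL_u^{n+1}$. For Schwartz $u$, on functions with $\hat f\in\mathcal S([0,\infty))$,
\begin{equation}\label{alg}
[B_u,L_u]=-T_{\partial_x\nabla E_n(u)},\qquad[X^*,P_u]=-\psi(L_u),\qquad I_+P_u=0 .
\end{equation}
The first two identities are proved in \cite{GH}. The third holds because $I_+B_uf=i\la f,v_n\ra$ and $I_+L_u^{n+1}f=-\la f,v_n\ra$.

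To eliminate $\Pi u$ from these formulas we use the Bock--Kruskal equation \cite{BK}. Its relation to $W$ was found in \cite{KLV}.

\begin{lemma}\label{BKlem}
Let $u\in C_b^\infty$ and $\kappa\in\R$. Let $W\in C_b^\infty$ have a bounded holomorphic extension to $\C_+$, with $\|W-1\|_\infty<1$. Suppose that $\Theta=\overline W(D+\kappa-u)W$ has a bounded holomorphic extension to the lower half-plane, with limit $\Theta_\infty$ at $-i\infty$. Then $\omega=|W|^2$ satisfies
\begin{equation}\label{BKeq}
(\kappa-u)\omega+\tfrac12|D|\omega+\tfrac12\omega|D|\log\omega=\Theta_\infty .
\end{equation}
\end{lemma}
\begin{proof}
We have $\im\Theta=-\frac12\partial_x\omega$. Hence $\Theta+\frac12(|D|-D)\omega$ is real and has a bounded holomorphic extension, so it equals $\Theta_\infty$. Take real parts and use $D\log W=|D|\log W$.
\end{proof}

For $u\in H^\infty$ the lemma applies with $\Theta_\infty=\kappa$. Inserting \eqref{expansion} in \eqref{BKeq} expresses $\nabla E_j(u)$ recursively by means of products and of the operator
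$$|D|f(x)=\frac1{2\pi}\int_\R\frac{2f(x)-f(x+h)-f(x-h)}{h^2}\,dh .$$
This defines $\nabla E_j(u)\in C_b^\infty$, and hence \eqref{BOn}, for $u\in C_b^\infty$. Next, $T_WT_{\overline W}=(T_{1/\omega})^{-1}$. Thus $B_u$ is a polynomial in Toeplitz operators whose symbols are polynomials in the $\nabla E_j(u)$. This defines $B_u$ for $u\in C_b^\infty$ as an anti-selfadjoint operator, bounded on every $H^r_+$.

If a sequence is bounded in $C_b^\infty$ and converges locally uniformly, the same is true of its image under $\nabla E_j$. The corresponding operators $B_u$ then converge strongly on every $H^r_+$.

\begin{proposition}\label{prop}
Let $u\in C^1(\R,C_b^\infty)$ solve \eqref{BOn}. Let $U'=B_{u(t)}U$, $U(0)=\mathrm{Id}$, and $\Omega_t=U(t)e^{itL_{u_0}^{n+1}}$. The unitary operator $\Omega_t$ maps $\mathcal D=\Dom X^*\cap H^\infty$ onto itself, and on $\mathcal D$,
\begin{equation}\label{inter}
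L_{u(t)}\Omega_t=\Omega_tL_{u_0},\qquad X^*\Omega_t=\Omega_t\big(X^*-t\psi(L_{u_0})\big),\qquad I_+\Omega_t=I_+ .
\end{equation}
Moreover, $\|\Omega_t^*k_{iy}-k_{iy}\|=O(1/y)$ as $y\to\infty$. If $u_0,u(t)\in H^\infty$, then $\Pi u(t)=\Omega_t\Pi u_0$.
\end{proposition}
\begin{proof}
Let $\chi_y=\sqrt{\pi y}\,k_{iy}=iy/(x+iy)$ and $A_y=T_{\overline{\chi_y}}=-iy(X^*-iy)^{-1}$. The operator $X^*A_y$ is bounded on each $H^r_+$, and $A_y\to\mathrm{Id}$ strongly there. For Schwartz $u$, \eqref{alg} gives
$$[X^*A_y,P_u]=-A_y\psi(L_u)A_y,\qquad P_uk_z=-(x-\bar z)^{-1}\psi(L_u)k_z .$$
By approximation, these identities and the first identity of \eqref{alg} hold for all $u\in C_b^\infty$, on $H^\infty_+$.

The first identity of \eqref{inter} follows, and so does $\partial_t\Omega_t=P_{u(t)}\Omega_t$ on $H_+^\infty$. Since $\|P_uk_{iy}\|=O(1/y)$, we obtain the estimate on $\Omega_t^*k_{iy}$. As $I_+f=\lim\la f,\chi_y\ra$, it gives $I_+\Omega_t=I_+$. For $f\in\mathcal D$, integration in time of the commutator identity gives
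$$X^*A_y\Omega_tf=\Omega_t\big(X^*A_yf-t\psi(L_{u_0})f\big)+o(1),\qquad y\to\infty .$$
Since $X^*$ is closed, $\Omega_tf\in\mathcal D$ and the second identity holds. The operator $\Omega_t^*$ is the one associated with the datum $u(t)$ and the time $-t$, so it also preserves $\mathcal D$. Finally, $L_u\chi_y\to-\Pi u$ for $u\in H^\infty$, which gives the last assertion.
\end{proof}

\subsection{Rough potentials}
Fix $0<\delta<\frac16$. For $\kappa\geq1$ put $\|f\|_{r,\kappa}=\|(|D|+\kappa)^rf\|$ and
$$\beta_M=\sup_{|I|=1}\|u_M\|_{L^2(I)},\quad|u|_*=\sup_MM^{2\delta-\frac12}\beta_M,\quad\epsilon_\kappa(u)=\kappa^{-\delta}\sum_M\beta_M(M+\kappa)^{\delta-\frac12}.$$
Note that $\epsilon_\kappa(u)\lesssim\kappa^{-2\delta}|u|_*$, $\beta_M\le[u]_M$, and $\|u_M\|_\infty\lesssim M^{1/2}\beta_M$.

\begin{lemma}\label{form}
We have $\sum_M|\la u_Mf,g\ra|\le C_\delta\,\epsilon_\kappa(u)\|f\|_{\frac12,\kappa}\|g\|_{\frac12,\kappa}$. Hence, if $|u|_*<\infty$, then $L_u$ is selfadjoint with form domain $H^{1/2}_+$, and bounded below in terms of $|u|_*$. If $u^j\to u$ in $\mathcal S'$ with $|u^j|_*$ bounded, then $L_{u^j}\to L_u$ in the strong resolvent sense.
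\end{lemma}
\begin{proof}
Write $1=\sum_l\chi_l^3$, with $\chi_l$ the integer translates of a bump function. We have $\|\chi_lu_M\|\lesssim\beta_M$. Writing $u_M$ as a derivative when $M\ge2$, we also get $\|\chi_lu_M\|_{-1,\kappa}\lesssim\beta_M/(M+\kappa)$. By interpolation,
$$\|\chi_lu_M\|_{\delta-\frac12,\kappa}\lesssim\beta_M(M+\kappa)^{\delta-\frac12},\qquad\sum_l\|\chi_lf\|^2_{\frac12,\kappa}\lesssim\|f\|^2_{\frac12,\kappa}.$$
The bound now follows from the rescaled product law $\|f\bar g\|_{\frac12-\delta,\kappa}\lesssim\kappa^{-\delta}\|f\|_{\frac12,\kappa}\|g\|_{\frac12,\kappa}$.

For the last assertion, the high frequencies of $u^j$ contribute uniformly little, and each $u^j_M$ converges boundedly and pointwise. So $T_{u^j}\to T_u$ strongly from $H_+^{1/2}$ to $H_+^{-1/2}$, and the resolvent identity concludes.
\end{proof}

Let $\chi$ be a real Schwartz function with $\chi(0)=1$ and $\operatorname{supp}\hat\chi\subset[-\frac14,\frac14]$. If $|u|_*<\infty$, the Schwartz functions
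\begin{equation}\label{approx}
u^j=\chi(\cdot/j)\sum_{M\le j}u_M
\end{equation}
converge to $u$ in $\mathcal S'$, with $|u^j|_*\lesssim|u|_*$ and $[u^j]_N\lesssim\sum_{N/8\le M\le8N}[u]_M$.

\subsection{A form of rank one}
Given a selfadjoint operator $L$ on $L^2_+$ and a function $F$ such that $F$ and $F'$ are bounded on its spectrum, define on $\Dom X^*$
$$Q[F](f,g)=i\la F(L)X^*f,g\ra-i\la F(L)f,X^*g\ra-\la F'(L)f,g\ra,\qquad Q_\zeta=Q\Big[\frac1{\cdot-\zeta}\Big].$$
This expression does not change when a real function of $L$ is added to $X^*$.

\begin{lemma}\label{rank}
If $L=L_u$ with $|u|_*<\infty$, then $Q_\zeta$ has rank at most one for every $\zeta\in\C\setminus[\inf\operatorname{spec}L,\infty)$.
\end{lemma}
\begin{proof}
The claim is that all $2\times2$ minors vanish. By analyticity, Lemma \ref{form} and \eqref{approx}, we may assume that $\zeta$ is very negative and that $u$ is Schwartz. Let $G=(L-\zeta)^{-1}$ and $h=Gf$. Differentiating $(\xi-\zeta)\hat h=\hat f+\widehat{uh}$ on $\xi>0$, we find that $h\in\Dom X^*$ and
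$$X^*h=GX^*f-iGh+\tfrac i{2\pi}I_+(h)\,G\Pi u .$$
By \eqref{green}, $2\pi Q_\zeta(f,g)=I_+(Gf)\big(\overline{I_+g}+\la G\Pi u,g\ra\big)$.
\end{proof}

\section{Proof of the explicit formula}\label{proof}
Fix $-\frac12\le s_-<0<s_+$. Following the frequency envelopes of \cite{Ta}, we call $\gamma:[1,\infty)\to(0,\infty)$ an \emph{envelope} if $\gamma(1)\ge1$, $N^{s_-}\gamma(N)$ is nonincreasing, and $N^{s_+}\gamma(N)$ is nondecreasing. For $y\ge1$ put
$$\Gamma_y(N)=\frac{\gamma(N)}{N\min(y,N^n)^{1/2}},\qquad\mu=1+s_++\frac n2 .$$
Then $N^{1+s_-}\Gamma_y(N)$ is nonincreasing and $N^\mu\Gamma_y(N)$ is nondecreasing. Fix an integer $m\ge2\mu$, and for $0<\tau\le1$ set
$$J_\tau(\lambda)=\frac1{1+\tau\lambda},\qquad F_\tau(\lambda)=\frac{(\tau\lambda)^m}{(1+\tau\lambda)^{m+1}}=\frac{(-\tau)^m}{m!}\partial_\tau^mJ_\tau(\lambda).$$

\begin{definition}
A selfadjoint operator $\Lambda\ge m$ on $L^2_+$ is \emph{$\gamma$-admissible} if its forms $Q_\zeta$, $\zeta<0$, have rank at most one and
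\begin{equation}\label{adm}
\la F_\tau(\Lambda)k_z,k_z\ra\le\Gamma_y(1/\tau)^2\qquad\text{for }0<\tau\le1,\ y=\im z\ge1 .
\end{equation}
\end{definition}
This property passes to strong resolvent limits. It implies
\begin{equation}\label{tail}
\|\mathbf 1_{[N,2N)}(\Lambda)k_z\|\lesssim\Gamma_y(N)\le\gamma(1)N^{-1/2}.
\end{equation}
We write $q_\tau(f,g)=Q[J_\tau](f,g)/Q[1](f,g)$ when $I_+f$ and $I_+g$ are nonzero. It tends to $1$ as $\tau\to0$, and the rank one property reads
\begin{equation}\label{mult}
q_\tau(f,g)\,q_\tau(h,h)=q_\tau(f,h)\,q_\tau(h,g).
\end{equation}

\subsection{The main estimate}
For a continuous real function $b$ on $[m,\infty)$, consider the problem
\begin{equation}\label{def}
f\in\Dom X^*\cap\Dom b(\Lambda),\qquad X^*f=b(\Lambda)f+\bar zf,\qquad I_+f=I_+k_z .
\end{equation}
By \eqref{green} it has at most one solution, and $\|f\|=1$. By \eqref{inter}, $\Omega_t^*k_z$ solves it when $b(\Lambda)=t\psi(L_{u_0})$.

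\begin{proposition}\label{key}
Let $\Lambda$ be $\gamma$-admissible, $|b(\lambda)|\le T\lambda^n$ and $y\ge1$. If $f$ solves \eqref{def}, then
$$\la F_\tau(\Lambda)f,f\ra\le C\,\Gamma_y(1/\tau)^2,\qquad|\tau\partial_\tau q_\tau(f,k_z)|\le C\tau^{1/m},$$
where $C$ depends only on $n$, $m$, $\gamma(1)$ and $T$.
\end{proposition}
\begin{proof}
Put $\rho(\tau)=\Gamma_y(1/\tau)^2$ and $\Phi(\tau)=q_\tau(f,k_z)$. The function $\rho$ is nondecreasing, $\tau^{-m}\rho$ is nonincreasing, and $\tau^m\le\rho\lesssim1$. We shall use the Landau--Kolmogorov inequality, on intervals of length between $\frac12$ and $1$:
\begin{equation}\label{LK}
\|g\|_\infty\le1\quad\Longrightarrow\quad\|g^{(a)}\|_\infty\lesssim(1+\|g^{(r)}\|_\infty)^{a/r},\qquad0\le a\le r .
\end{equation}

\emph{Step 1. Pointwise bounds.} Let $w=\re z+iy'$ with $y'\ge y$. Then $Q[1](f,k_w)=2\sqrt{yy'}$ and
\begin{equation}\label{Qf}
\begin{aligned}
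Q[F](f,k_w)&=\la(ibF+(y+y')F-F')(\Lambda)f,k_w\ra,\\
Q[F](f,f)&=\la(2yF-F')(\Lambda)f,f\ra .
\end{aligned}
\end{equation}
The same formulas hold for $k_z$ in place of $f$, with $b=0$. In particular $q_\tau(f,f)=\la(J_\tau+\frac\tau{2y}J_\tau^2)(\Lambda)f,f\ra\in(0,1]$. By \eqref{tail}, $c\le q_\tau(k_w,k_w)\le1$ for some $c>0$. By \eqref{mult}, $|\Phi|\le1$ and $c\le|q_\tau(k_z,k_w)|\le1$. Since $|F_\tau'|\le F_\tau$ on $[m,\infty)$, we also have
\begin{equation}\label{Ff}
\la F_\tau(\Lambda)f,f\ra\lesssim|\tau^m\partial_\tau^mq_\tau(f,f)|=\Big|\tau^m\partial_\tau^m\frac{|\Phi|^2}{q_\tau(k_z,k_z)}\Big| .
\end{equation}

\emph{Step 2. Choice of the height.} Fix $\tau$ and take $y'=\max(y,\tau^{-n})$, so that
\begin{equation}\label{height}
\frac{y'}y\,\Gamma_{y'}(1/\tau)^2=\rho(\tau).
\end{equation}
The point $w$ is kept fixed when we differentiate. Say that a function $g$ is \emph{good} if $|\tau^ag^{(a)}(\tau)|\lesssim\rho(\tau)^{\min(a,m)/m}$ for $0\le a\le m+n$. Products of good functions are good, and so are reciprocals of good functions whose modulus is bounded below.

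The function $g=q(k_z,k_w)$ is good. Indeed, for $a\ge m$, the function $\tau^a\partial_\tau^aJ_\tau$ and its $\lambda$-derivative are $O(F_\tau)$. So \eqref{Qf}, Cauchy--Schwarz, \eqref{adm} and \eqref{height} give $|\tau^ag^{(a)}(\tau)|\lesssim\rho(\tau)$. For $\tau'\ge\tau/2$ we have $\tau'^{-m}F_{\tau'}\lesssim\tau^{-m}F_\tau$, so likewise $|g^{(m)}|\lesssim\tau^{-m}\rho(\tau)$ on $[\tau/2,1]$. Now \eqref{LK} covers $a<m$.

In the same way $q(k_z,k_z)$ is good. Hence $\Xi=q(k_z,k_w)/q(k_z,k_z)$ is good, $|\Xi|\ge c$, and $\Phi\,\Xi=q(f,k_w)$ by \eqref{mult}.

With $\vartheta=\tau\partial_\tau$, introduce the operator
$$\W=\tau^m\partial_\tau^{m+n}\tau^n=(\vartheta+1)\cdots(\vartheta+n)\,\tau^m\partial_\tau^m .$$
It satisfies $\W J_\tau=(-1)^m(m+n)!\,F_\tau J_\tau^n$. Since $|b|J_\tau^n\le T\tau^{-n}\le Ty'$, formulas \eqref{Qf} and \eqref{height} give
\begin{equation}\label{Wprod}
|\W(\Phi\,\Xi)(\tau)|\lesssim\la F_\tau(\Lambda)f,f\ra^{1/2}\rho(\tau)^{1/2}.
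\end{equation}

\emph{Step 3. Closing the estimate.} Let $B=1+\sup_\tau|\W\Phi|/\rho$. Each $\tau^a\Phi^{(a)}$ is bounded, because $f\in\Dom X^*$. So $B$ is finite if we replace $\gamma(N)$ by $\gamma(N)+\varepsilon N$, $0<\varepsilon<1$. This preserves \eqref{adm}, \eqref{height} and the listed properties of $\rho$, and we let $\varepsilon\to0$ at the end.

A bounded solution of $(\vartheta+j)g=h$, $j\ge1$, is given by $g(\tau)=\int_0^1h(\tau v)v^{j-1}dv$. As $\rho$ is nondecreasing, it follows that $|\tau^a\Phi^{(a)}|\lesssim B\rho$ for $m\le a\le m+n$. With \eqref{LK} on $[\tau/2,1]$, we get
\begin{equation}\label{Phi}
|\tau^a\Phi^{(a)}|\lesssim(B\rho)^{\min(a,m)/m},\qquad0\le a\le m+n .
\end{equation}
By \eqref{Ff} and the Leibniz rule, $\la F_\tau(\Lambda)f,f\ra\lesssim B\rho$.

Let $\theta=1-\frac1{m+n}$. We claim that
$$|\tau^a\Phi^{(a)}|\lesssim B^\theta\rho^{\min(a,m-1)/m},\qquad0\le a<m+n .$$
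If $a<m$ or $B\rho\le1$, this follows from \eqref{Phi}. If $B\rho>1$, then \eqref{LK}, rescaled to $[\tau/2,\tau]$ and with $r=m+n$, gives the stronger bound $(B\rho)^\theta$.

Now $\W(\Phi\,\Xi)-\Xi\,\W\Phi$ is a linear combination of products $\tau^a\Phi^{(a)}\cdot\tau^{a'}\Xi^{(a')}$ with $a'\ge1$ and $m\le a+a'\le m+n$. Each of them is $O(B^\theta\rho)$. With \eqref{Wprod} we obtain $B\lesssim B^{1/2}+B^\theta$, so $B\lesssim1$. Both assertions follow, since $\rho\lesssim\tau$ when $\varepsilon=0$.
\end{proof}

\subsection{Removing the truncation}
Let $K$ be bounded and selfadjoint. Then $X^*-K-z$ is invertible for $z\in\C_+$, and we define $k_z^K$ by
$$\la f,k_z^K\ra=2\sqrt{\pi y}\cdot\frac1{2i\pi}I_+\big[(X^*-K-z)^{-1}f\big].$$
Test with $f=(X^*-K-z)h$, first for $I_+h=0$ and then for general $h$. By \eqref{green}, $k_z^K\in\Dom X^*$, $(X^*-K-\bar z)k_z^K=0$ and $I_+k_z^K=I_+k_z$. Using \eqref{green} again, $\la k_z^K,k_w^K\ra=\la k_z,k_w\ra$. Thus $k_z\mapsto k_z^K$ extends to an isometry $V_K$, and
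\begin{equation}\label{VK}
V_K^*f(z)=\frac1{2i\pi}I_+\big[(X^*-K-z)^{-1}f\big].
\end{equation}

\begin{proposition}\label{conv}
Let $\Lambda_j$ be $\gamma$-admissible and converge to $\Lambda$ in the strong resolvent sense. Let $b_j\to b$ locally uniformly, with $|b_j(\lambda)|\le T\lambda^n$. Let $y\geq1$, let $f_j$ solve \eqref{def} for $(\Lambda_j,b_j)$, and let $g_R$ solve it for $(\Lambda,b^R)$, where $b^R(\lambda)=b(\min(\lambda,R))$. Then $f_j$ and $g_R$ converge strongly to the same limit as $j,R\to\infty$.
\end{proposition}
\begin{proof}
The $f_j$ and $g_R$ are unit vectors. It therefore suffices to prove $\la f,g\ra=1$ for any weak limit points $f$ of $(f_j)$ and $g$ of $(g_R)$. Let $q^j$ be associated with $\Lambda_j$, and
$$H_{j,R}(\tau)=q^j_\tau(f_j,g_R)=\frac{q^j_\tau(f_j,k_z)\,q^j_\tau(k_z,g_R)}{q^j_\tau(k_z,k_z)} .$$
Let $j\to\infty$ and then $R\to\infty$, along subsequences. On fixed vectors, $q^j\to q$ boundedly and pointwise. By Proposition \ref{key} and Ascoli's theorem, the iterated limit $\widetilde H$ of $H_{j,R}$ exists, is bounded, and tends to $1$ as $\tau\to0$.

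On the other hand, $\frac1{n!}\partial_\tau^n\tau^nJ_\tau=J_\tau^{n+1}=:F$, so that
$$\frac{2y}{n!}\partial_\tau^n\tau^nH_{j,R}=\la(ib_jF+2yF-F')(\Lambda_j)f_j,g_R\ra-i\la F(\Lambda_j)f_j,b^R(\Lambda)g_R\ra .$$
The functions $b_jF$ and $b^RF$ converge uniformly to $bF$, which vanishes at infinity. The iterated limit of the right-hand side is thus $\la(2yF-F')(\Lambda)f,g\ra$, with locally uniform bounds in $\tau>0$.

Put $H(\tau)=\la(J_\tau+\frac\tau{2y}J_\tau^2)(\Lambda)f,g\ra$. We have shown that $\partial_\tau^n\tau^n(H-\widetilde H)=0$ as a distribution. So $H-\widetilde H$ is a bounded linear combination of $\tau^{-1},\dots,\tau^{-n}$, and it vanishes. Letting $\tau\to0$ gives $\la f,g\ra=1$.
\end{proof}

\subsection{Admissibility and the spaces $Y^s_n$}
In the rest of this section, $s_-=3\delta-\frac12$, $\eta=\delta/(2\mu)$, and $m=2l$ with an integer $l\ge(\mu+1)/\eta$. Constants may depend on $n,\delta,s_+,l$. We abbreviate $k=k_z$ and $\Gamma=\Gamma_y$, where $y\ge1$.

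Suppose that $[u]_M\le B\gamma(M)$ for all $M$. Summing over intervals of length $M^n$, and using Bernstein's inequality, we get
\begin{equation}\label{uM}
\|k\,\partial^au_M\|\lesssim BM^{a+1}\Gamma(M),\qquad\|\partial^au_M\|_\infty\lesssim BM^{a+1+\frac{n+1}2}\Gamma(M).
\end{equation}
This holds for $a\ge0$, and for $a=-1$ if $M\ge2$. For $M\ge2$, the product rule also gives
\begin{equation}\label{ibp}
\|u_Me\|_{-1,N}\le\|e\,\partial^{-1}u_M\|+N^{-1}\|e'\,\partial^{-1}u_M\| .
\end{equation}

\begin{lemma}\label{lin}
Let $u\in H^\infty$, $|u|_*\le A$, and $[u]_M\le B\gamma(M)$ for all $M$. For $N\ge N_0(A)$,
$$\Big\|\Big(\frac{L_u}{L_u+N}\Big)^lk+\frac{D^{l-1}}{(D+N)^l}T_uk\Big\|\le C(A)(1+B)N^{-\delta}\,\Gamma(N).$$
\end{lemma}
\begin{proof}
Write $u=v+w$ with $v=\sum_{M\le N^{1-\eta}}u_M$. Then $\|v\|_\infty\lesssim N^{1-2\delta}$ and $\|\partial^av\|_\infty\lesssim N^{(1-\eta)(a+1)}$. Hence, with $v$ in place of $u$, each of the two terms is $O(N^{-\eta l})=O(N^{-1}\Gamma(N))$. With $G_u=(L_u+N)^{-1}$,
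\begin{equation}\label{tele}
(L_uG_u)^lk-(L_vG_v)^lk=-\sum_{a=0}^{l-1}(L_uG_u)^{l-1-a}G_u\,T_w\,(\delta_{a0}k+e_a),
\end{equation}
where $e_0=-G_vL_vk$ and $e_a=NG_v(1-NG_v)^{a-1}G_vL_vk$ for $a\ge1$.

Let $p=2(n+1)/\delta$ and $|e|_p=\|e/k\|_{L^p(|k|^2dx)}$. By the Cayley transform and the theorem of M.~Riesz, $\Pi$ is bounded for $|\cdot|_p$, uniformly in $z$. So is $NG_0$. Indeed, on $L^2_+$ it is the convolution with $Nh(N\cdot)$ for some $h$ with $(1+|x|)h\in L^1$, and $|k(x)/k(x')|\le1+|x-x'|$. By a Neumann series, $NG_v$ and $DG_v$ are bounded for $|\cdot|_p$ as well. Since $|L_vk|_p\lesssim N^{1-2\delta}$, we obtain
$$|e_a|_p+N^{-1}|e_a'|_p\lesssim N^{-2\delta}.$$

By H\"older's inequality and \eqref{uM}, $\|e\,\partial^au_M\|\lesssim BM^{a+1+\delta/2}\Gamma(M)|e|_p$. Interpolating with \eqref{ibp} for $M\geq N$, we get
$$\|u_Me\|_{-\frac12,N}\lesssim B(M+N)^{-\frac12}M^{1+\frac\delta2}\Gamma(M)\big(|e|_p+N^{-1}|e'|_p\big).$$
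We sum over $M>N^{1-\eta}$, using the monotonicity properties of $\Gamma$:
$$N^{-\frac12}\|we\|_{-\frac12,N}\lesssim BN^\delta\,\Gamma(N)\big(|e|_p+N^{-1}|e'|_p\big).$$

By Lemma \ref{form}, $(L_uG_u)^jG_u$ has norm $O(N^{-1/2})$ from $\|\cdot\|_{-\frac12,N}$ to $L^2$. It differs from $(DG_0)^jG_0$ by $O(N^{-1/2-2\delta})$ in that norm. So \eqref{tele} equals $-(DG_0)^{l-1}G_0T_wk+O(BN^{-\delta}\Gamma(N))$.
\end{proof}

\begin{proposition}\label{static}
Let $u\in H^\infty$ and let $\gamma$ be an envelope.
\begin{enumerate}
\item If $[u]_N\le\gamma(N)$ for all $N$, then $L_u+\kappa_0$ is $C\gamma$-admissible, with $\kappa_0$ and $C$ depending only on $\gamma(1)$.
\item If $\kappa_0\geq1$ and $L_u+\kappa_0$ is $\gamma$-admissible, then $[u]_N\le C\gamma(N)$ for all $N$, with $C$ depending only on $\gamma(1)$ and $\kappa_0$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) We have $|u|_*\le\gamma(1)$, so Lemma \ref{form} provides $\kappa_0\geq1$ with $L_u+\kappa_0\ge m$. By \eqref{uM} and \eqref{ibp},
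$$\|D^{l-1}(D+N)^{-l}T_uk\|\lesssim\sum_M\min(1,M/N)^l\,\Gamma(M)\lesssim\Gamma(N).$$
Lemma \ref{lin} gives $\|(L_uG_u)^lk\|\lesssim\Gamma(N)$ for large $N$. On the spectrum of $L_u$, for $N\ge2\kappa_0$,
\begin{equation}\label{Fcomp}
F_{1/N}(\lambda+\kappa_0)\lesssim\Big|\frac\lambda{\lambda+N}\Big|^m+N^{-m}.
\end{equation}
This proves \eqref{adm}, up to a constant, for small $\tau$. For the remaining $\tau$ it is trivial. The rank condition is Lemma \ref{rank}.

(2) We use the identity $u=2\re(T_uk/k)-\la T_uk,k\ra$. It is the Cayley transform of the corresponding identity on the circle; compare \cite[Lemma 3.1]{Wg}. We have $k\Delta_M(g/k)=\Delta_Mg+(x-\bar z)^{-1}[\Delta_M,x]g$, where $[\Delta_M,x]$ is a bounded multiplier at frequency $M$. Hence
\begin{equation}\label{rec}
\|u_Mk\|\lesssim\|\mathbf 1_{[M/2,2M]}(D)T_uk\|\ \ (M\ge2),\qquad\|u_1k\|\lesssim\|\mathbf 1_{[0,2]}(D)T_uk\|+|\la T_uk,k\ra| .
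\end{equation}

We first bound $|u|_*$, taking $y=1$. By \eqref{tail} and $\Gamma(N)\lesssim N^{-1/2-3\delta}$, we have $\|(L_u+\kappa_0)^{1/2+2\delta}k\|\lesssim1$. In particular $|\la T_uk,k\ra|\lesssim1$. Suppose that $\kappa\ge\kappa_0$ and $C_\delta\epsilon_\kappa(u)\le\frac12$. Then $L_u+\kappa\le2(D+\kappa)$, and operator monotonicity gives
$$\|T_uk\|_{2\delta-\frac12,\kappa}\lesssim\|Dk\|+\|(L_u+\kappa)^{2\delta-\frac12}L_uk\|\lesssim1 .$$
By \eqref{rec}, $\beta_M\lesssim(M+\kappa)^{1/2-2\delta}$, and so $\epsilon_\kappa(u)\lesssim\kappa^{-\delta}$. Now $\epsilon_{\kappa/2}(u)\le2\epsilon_\kappa(u)$, and $\epsilon_\kappa(u)\to0$ as $\kappa\to\infty$. By descending induction on dyadic $\kappa$, the assumption $C_\delta\epsilon_\kappa(u)\le\frac12$ holds for some $\kappa$ depending only on $\gamma(1)$ and $\kappa_0$. Hence $|u|_*\lesssim1$.

Next, let $B=\sup_N[u]_N/\gamma(N)<\infty$. For large $N$, \eqref{tail} gives $\|(L_uG_u)^lk\|\lesssim\Gamma(N)$. Apply \eqref{rec} and Lemma \ref{lin} with $y=N^n$:
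$$[u]_N\lesssim N^{\frac n2+1}\sup_{\re z}\|D^{l-1}(D+N)^{-l}T_uk\|\lesssim(1+BN^{-\delta})\gamma(N).$$
For bounded $N$ we use $[u]_N\le N^{n/2}\beta_N\lesssim1$. Thus $B\le C+B/2$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Choose $\delta$ and $s_+$ with $s_-<s<s_+$.

\emph{Uniqueness in (1).} The vector $\Omega_t^*k_z$ of Proposition \ref{prop} is the unique solution of \eqref{def}, so it is determined by $u_0$. By \eqref{inter} and \eqref{poisson}, so is $u(t)$.

\emph{A priori bound.} For $u_0\in H^\infty$, a solution in $C^1(\R,H^\infty)$ exists by Lemma \ref{exist}. Apply Proposition \ref{static}(1) to $u_0$, Proposition \ref{key} to $f=\Omega_t^*k_z$, and Proposition \ref{static}(2) to $u(t)$. We find, for $|t|\le T$,
\begin{equation}\label{apriori}
[u_0]_N\le\gamma(N)\ \text{ for all }N\quad\Longrightarrow\quad[S(t)u_0]_N\le C(\gamma(1),T)\,\gamma(N)\ \text{ for all }N .
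\end{equation}
Given $u_0\in Y^s_n$, the envelope
\begin{equation}\label{env}
\gamma(N)=\sup_M\min\big((M/N)^{s_-},(M/N)^{s_+}\big)\big([u_0]_M+\mathbf 1_{M=1}\big)
\end{equation}
dominates $[u_0]_N$ and satisfies $\sum_NN^{2s}\gamma(N)^2\lesssim1+\|u_0\|^2_{Y^s_n}$. So \eqref{apriori} bounds the $Y^s_n$ norm of the solution.

\emph{Construction of the flow and proof of (3).} Closed balls of $Y^s_n$ are compact and metrizable for the topology of $\mathcal S'$. Let $u_0^j\in H^\infty$ be bounded in $Y^s_n$ with $u_0^j\to u_0$ in $\mathcal S'$, as in \eqref{approx}, and let $t_j\to t$. These data have a common envelope $CN^{-s}$. Let $\Omega^j$ be the operator of Proposition \ref{prop} for $(u_0^j,t_j)$, and let $V_R=V_K$ with $K=t\psi(\min(L_{u_0},R))$.

The $k_z$ with $y\ge1$ span a dense subspace. By Proposition \ref{conv}, $(\Omega^j)^*$ and $V_R$ converge strongly to the same isometry. By \eqref{VK}, its adjoint is the operator $\Omega_t$ of \eqref{Omega}. If $v$ is a limit point of $S(t_j)u_0^j$ in $\mathcal S'$, then Lemma \ref{form} gives
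$$(L_v+\kappa)^{-1}=\Omega_t(L_{u_0}+\kappa)^{-1}\Omega_t^*$$
for large $\kappa$. This determines $v$. So $S(t_j)u_0^j$ converges to a limit $S(t)u_0$ that is independent of the approximation and satisfies \eqref{apriori}.

The same argument for $(S(t_j)u_0^j,-t_j)$ shows that $\Omega^j$ also converges strongly. Hence $\Omega_t$ is unitary, $L_{u(t)}=\Omega_tL_{u_0}\Omega_t^*$, and \eqref{formula} follows from \eqref{poisson}. If $u_0\in L^2$, we take $u_0^j\to u_0$ in $L^2$ and pass to the limit in $\Pi S(t)u_0^j=\Omega^j\Pi u_0^j$.

\emph{Proof of (2).} A diagonal argument gives continuity for $\mathcal S'$ on bounded sets. The group law and translation invariance then pass to the limit. Now let $u_0^j\to u_0$ in $Y^s_n$ and $t_j\to t$. Passing to a subsequence, we may assume that $\sum_j\|u_0^j-u_0\|_{Y^s_n}<\infty$. As in \eqref{env}, the data then have a common envelope with $\sum N^{2s}\gamma(N)^2<\infty$.

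By \eqref{apriori}, it suffices to show that $\Delta_N(S(t_j)u_0^j-S(t)u_0)(x_j)\to0$ for each $N$ and each sequence $x_j$. Along a further subsequence, $u_0^j(\cdot+x_j)$ and $u_0(\cdot+x_j)$ have the same limit in $\mathcal S'$. So the claim follows from continuity for $\mathcal S'$. The extension is unique because $C_b^\infty$ is dense in $Y^s_n$.

\emph{Existence in (1).} We have $C_b^\infty=\bigcap_sY^s_n$. If $u_0\in C_b^\infty$, the solutions with data \eqref{approx} are bounded in $C_b^\infty$, locally uniformly in $t$. We can therefore pass to the limit in the time-integrated form of \eqref{BOn}. \qed

\section{Optimality}\label{opt}
We use chirps that focus at time $1$, as in the dispersive blow-up of Bona and Saut \cite{BS}. Fix $\phi$ with $\hat\phi\in C_c^\infty(0,1)$ and $\phi(0)=1$, and let $\varphi=|\phi|^2$. Let $\zeta(x)=(x/(n+1))^{1/n}$ for $x>0$, and let $\Theta$ be a primitive of $\zeta$. For $b\in C_c^\infty(1,2)$ and $j\in\mathbb Z$ put
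$$e_j[b]=N^{-n/2}\,b(x/N^n)\,e^{ij\Theta(x)} .$$
Fix a real $a\in C_c^\infty(1,2)$ with $\|a\|=1$, and set $q_{N,\varepsilon}=2\varepsilon N^{1/2}\re e_1[a]$.

\begin{lemma}\label{chirp}
For every $v\in C_c^\infty$ and $\varepsilon>0$,
$$\limsup_{N\to\infty}\int\varphi\,S(1)(v+q_{N,\varepsilon})\,dx\le\int\varphi\,S(1)v\,dx-\varepsilon^2 .$$
\end{lemma}
\begin{proof}
Let $q=q_{N,\varepsilon}$ and $\hbar=N^{-n-1}$. Write $f=\mathcal O(\rho)$ if $\|\partial^rf\|\le C_r\rho N^r$ for all $r$. Then
\begin{equation}\label{wkb}
N^{-1}De_j[b]=e_j[j\zeta b]+\mathcal O(\hbar),\qquad N^{-1}q\,e_j[b]=\varepsilon\hbar^{1/2}\big(e_{j+1}[ab]+e_{j-1}[ab]\big).
\end{equation}
By nonstationary phase, $\Pi e_1[b]=e_1[b]+\mathcal O(N^{-\infty})$ and $\Pi e_{-1}[b]=\mathcal O(N^{-\infty})$.

\emph{Step 1. A quasimode.} Let $\mathcal A=N^{-n}(X^*-\psi(L_q))$. Each factor $N^{-1}T_q$ gains $\hbar^{1/2}$, and $X^*\Pi f=\Pi(xf)$. So \eqref{wkb} gives
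\begin{align*}
\mathcal A\Pi e_j[b]&=\Pi e_j[(1-j^n)xb]+\mathcal O(\hbar^{1/2})\qquad(j=0,2),\\
\mathcal A\Pi e_1[a]&=\hbar^{1/2}\Pi(e_0[b_0]+e_2[b_2])+\mathcal O(\hbar),
\end{align*}
with $b_0,b_2\in C_c^\infty(1,2)$ independent of $N$. Therefore
$$g=\Pi e_1[a]-\hbar^{1/2}\Pi\Big(e_0\Big[\frac{b_0}x\Big]+e_2\Big[\frac{b_2}{(1-2^n)x}\Big]\Big)$$
satisfies $\mathcal Ag=\mathcal O(\hbar)$.

Any product of the operators $N^{-1}D$ and $N^{-1}T_q$ maps $g$ to $f_0+\Pi f_1+\mathcal O(N^{-\infty})$, where $f_0,f_1$ are supported in $[N^n,2N^n]$ and $\|f_1\|\lesssim\hbar^{1/2}$. On the support of $v$, the function $f_0$ vanishes and all derivatives of the Cauchy integral $\Pi f_1$ are $O(N^{-n/2}\hbar^{1/2})$. Hence every term of $N^{-n}L_{v+q}^ng$ containing $T_v$ is $\mathcal O(\hbar)$. We have obtained
\begin{equation}\label{quasi}
\|(X^*-\psi(L_{v+q}))g\|\lesssim N^{-1},\qquad\|\Pi(v+q)-\varepsilon N^{1/2}g\|\lesssim1 .
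\end{equation}
Also $\|g\|\to1$, and $\la Dg,g\ra\le N(1+o(1))$ because $\zeta\le1$ on $(1,2)$.

\emph{Step 2. Convergence of the propagators.} By \eqref{wkb}, $\|q\|\lesssim\varepsilon N^{1/2}$ and $\|q\|_{H^{-1}}\lesssim\varepsilon N^{-1/2}$. So $v+q$ is bounded in $L^\infty\cap H^{-1/2}$, and it tends to $v$ pointwise. For $y\ge1$ and large $M$,
$$\|(L_{v+q}+M)^{-1}L_{v+q}k_z\|\lesssim\|L_{v+q}k_z\|_{-1,M}\lesssim(My)^{-1/2}.$$
Take $s_-=-\frac12$, $s_+=1$, $m=n+4$, and $\kappa_0$ large. By \eqref{Fcomp}, the operators $\Lambda_N=L_{v+q}+\kappa_0$ are admissible for one envelope $\gamma(M)=CM^{1/2}$. They converge to $\Lambda=L_v+\kappa_0$ in the strong resolvent sense.

Let $\Omega^N$ and $\Omega$ be the propagators at time $1$ for $v+q$ and $v$. Proposition \ref{conv}, applied to this sequence and to the constant sequence, gives $\phi_N:=(\Omega^N)^*\phi\to\phi_\infty:=\Omega^*\phi$.

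\emph{Step 3. The defect.} Let $w=S(1)(v+q)$ and $h=\Omega^Ng$. By \eqref{quasi} and Proposition \ref{prop}, $\|X^*h\|\lesssim N^{-1}$ and $\|\Pi w-\varepsilon N^{1/2}h\|\lesssim1$. The first bound implies $\|T_{\bar\phi}h-h\|\lesssim N^{-1}$ and $\|\hat h\|_\infty\lesssim N^{-1/2}$. In particular $\widehat{h\,\Pi w}$ is bounded on $[0,1]$. Thus
$$\la T_w\phi,h\ra=\la\Pi w,T_{\bar\phi}h\ra+\la\phi,h\,\Pi w\ra=\varepsilon N^{1/2}(1+o(1)).$$
It follows that $|\la\Lambda_N\phi_N,g\ra|=|\la(L_w+\kappa_0)\phi,h\ra|=\varepsilon N^{1/2}(1+o(1))$.

Split $\Lambda_N=\min(\Lambda_N,R)+(\Lambda_N-R)_+$. Since $\la\Lambda_Ng,g\ra\le N(1+o(1))$, Cauchy--Schwarz gives $\liminf\la(\Lambda_N-R)_+\phi_N,\phi_N\ra\ge\varepsilon^2$. Hence
$$\liminf_{N\to\infty}\la\Lambda_N\phi_N,\phi_N\ra\ge\la\min(\Lambda,R)\phi_\infty,\phi_\infty\ra+\varepsilon^2 .$$
Let $R\to\infty$, and note that $\la\Lambda_N\phi_N,\phi_N\ra=\la(D+\kappa_0)\phi,\phi\ra-\int\varphi w$.
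\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
The assertion about $H^{-1/2}$ is Lemma \ref{chirp} with $v=0$. For the first assertion, let $\alpha>0$ and $\varepsilon_j=\alpha j^{-1/2}$. By the lemma we can choose $N_{j}\ge4N_{j-1}$ inductively so that $v_J=\sum_{j\le J}q_{N_j,\varepsilon_j}$ satisfies
$$\int\varphi\,S(1)v_J\,dx\le-\frac12\sum_{j\le J}\varepsilon_j^2\longrightarrow-\infty .$$
We have $\|\partial^rq_{N,\varepsilon}\|_\infty\lesssim\varepsilon N^{r-(n-1)/2}$, on a support of length $N^n$. So $q_{N,\varepsilon}$ has norm $O(\varepsilon)$ in each of the first three spaces. The supports are separated, $\varepsilon_j\to0$, and $\frac{2n}{n-1}>2$. Therefore $v_J$ converges in these spaces, with norm $O(\alpha)$. For $s<-\frac12$ the same holds in $H^s$, because $\|q_{N,\varepsilon}\|_{H^s}\lesssim\varepsilon N^{\max(s,-1)+1/2}$.
\end{proof}

\section{Classification of traveling waves}\label{class}
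Put $\Psi(\lambda)=\lambda^{n+1}+c\lambda$. Condition \eqref{speed} says that $\Psi[a_j,b_j]=0$. Each interval $[a_j,b_j]$ then contains a real zero of $\Psi'$, which gives the bound on $\nu$ in Theorem \ref{tw}.

\subsection{Multiphase profiles}
Here we follow the Baker--Akhiezer method of \cite{DK}. Let $p$ be any polynomial satisfying \eqref{BA} at some $z\in\C$, and write $|p|^2$ for the polynomial $p(\lambda)\overline{p(\bar\lambda)}$. The function $e^{2y\lambda}|p|^2/d_j$ has zero divided difference at $(a_j,b_j)$. Let $m_j\geq0$ be its value at these points. For $h$ analytic near $[a_j,b_j]$,
\begin{equation}\label{res}
\sum_{\lambda\in\{a_j,b_j\}}\operatorname{Res}_\lambda\frac{h|p|^2}d=m_j\,(he^{-2y\lambda})[a_j,b_j].
\end{equation}

Take $h=a_0-\lambda$ and $y\ge-\varepsilon$, with $\varepsilon>0$ small. By \eqref{res}, the sum of all residues of $h|p|^2/d$ is at most $-c_0\sum_{j\geq1}|p(a_j)|^2$, with $c_0>0$ independent of $z$. If $\deg p<\nu$, this sum is zero, so $p=0$. Hence $p_z$ exists, is unique, and is holomorphic in $z$. For $p=p_z$ the sum is $\sum(a_j+b_j)-2\re\varsigma(z)$, an affine function of the $p_z(a_j)$. So $p_z$ is bounded for $y\ge-\varepsilon$, and \eqref{profile} belongs to $C_b^\infty$. By \eqref{BA}, $p_z\to\prod(\lambda-b_j)$ as $y\to+\infty$.

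Now take $h=(a_0-\lambda)^{-1}$ and $y\le0$. The same argument gives a unique $\tilde p_z=\lambda^\nu-\tilde\varsigma(z)\lambda^{\nu-1}+\cdots$ such that $(a_0-\lambda)\tilde p_z$ satisfies \eqref{BA}. It is bounded and holomorphic in $z$, and it tends to $\prod(\lambda-a_j)$ as $y\to-\infty$.

For real $x$, \eqref{res} with $h=1$ shows that $|p_x|^2/d$ has residue $-1$ at $a_0$. So $|p_x(a_0)|$ is a positive constant, and $U=Dp_x(a_0)/p_x(a_0)-a_0$ is real. Differentiating \eqref{BA} in $x$ shows that $(D-\lambda-U)p_x$ satisfies \eqref{BA}. This polynomial vanishes at $a_0$, so
\begin{equation}\label{ode}
(D-\lambda-U)p_x=(a_0-\lambda)\tilde p_x,\qquad U=\varsigma-\tilde\varsigma-a_0 .
\end{equation}
The function $\varsigma+\overline{\tilde\varsigma}$ is real and has a bounded holomorphic extension to $\C_+$. It is therefore equal to its limit $\sum(a_j+b_j)$. Hence $U$ is the profile $u$ of \eqref{profile}.

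By \eqref{ode}, Lemma \ref{BKlem} applies to $W=\lambda^{-\nu}p_x(\lambda)$ for $\lambda=-\kappa$ very negative, with $\Theta_\infty=\lambda^{-2\nu}d(\lambda)$. So $\kappa|p_x|^2/d$ solves \eqref{BKeq} with right-hand side $\kappa$, and \eqref{expansion} gives
$$\frac{|p_x|^2}{d}=-\frac1\lambda+\sum_{j\ge0}\frac{\nabla E_j(u)}{\lambda^{j+2}} .$$
Multiply by $\Psi$ and sum the residues:
$$\nabla E_n(u)+cu=\sum_{j=1}^\nu m_j\Psi[a_j,b_j]-\Psi(a_0).$$
Under \eqref{speed} this is constant, so $u(x-ct)$ solves \eqref{BOn}.

\subsection{Every traveling wave is a multiphase profile}
Let $u\in C_b^\infty$, $L=L_u$, and suppose that $u(x-ct)$ solves \eqref{BOn}. By the first identity of \eqref{alg}, the bounded selfadjoint operator $K=iB_u-cT_u$ commutes with $L$. Differentiation in $t$ shows that
$$V_t:=(e^{ictD}\Omega_t)^*=e^{it(K-\Psi(L))}.$$
By \eqref{inter}, $X^*V_t=V_t(X^*+t\Psi'(L))$ on $\mathcal D$.

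\emph{Step 1. The joint spectral measure.} For $\zeta$ below the spectrum, the rank one Hermitian form $Q_\zeta$ is invariant under $V_t$. So $Q_\zeta(V_tf,g)=\alpha\,Q_\zeta(f,g)$ on $\mathcal D$, for a constant $\alpha$. Take $f=g=k_{iy}$, divide by $2y$, and let $y\to\infty$. Since $\|V_tk_{iy}-k_{iy}\|\to0$, \eqref{Qf} shows that both forms equal $\la(L-\zeta)^{-1}k_{iy},k_{iy}\ra+o(1)$. This is bounded below by Jensen's inequality, so $\alpha=1$. By uniqueness of Cauchy transforms,
$$Q[F](V_tk_z,k_w)=Q[F](k_z,k_w),\qquad F\in C_c^\infty(\R).$$

Let $r_z=k_z/(2\sqrt{\pi y})$, so that $\la f,r_z\ra=f(z)$. Let $E(d\lambda,d\beta)$ be the joint spectral measure of $(L,K)$, and
$$\sigma=\sigma^{z,w}=e^{i(\bar z-w)\lambda}\la E(d\lambda,d\beta)r_z,r_w\ra .$$
By \eqref{Qf}, the preceding identity with $F=\phi\,e^{it\Psi+i(\bar z-w)\lambda}$, $\phi\in C_c^\infty$, becomes
\begin{equation}\label{transport}
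\int\partial_\lambda\Phi(\lambda,\beta)\,d\sigma=\int\frac d{d\lambda}\big[\Phi(\lambda,\Psi(\lambda))\big]\,d\sigma
\end{equation}
for $\Phi=\phi(\lambda)e^{it\beta}$. By Fourier synthesis, it holds for all smooth $\Phi$ compactly supported in $\lambda$.

Thus $\partial_\lambda\sigma=0$ off the curve $\mathcal C=\{\beta=\Psi(\lambda)\}$. Next take $\Phi=\varepsilon\phi(\lambda)\chi((\beta-\Psi(\lambda))/\varepsilon)$, with $\chi\in C_c^\infty$, $\chi(0)=0$ and $\chi'(0)=1$, and let $\varepsilon\to0$. We find $\int_{\mathcal C}\phi\,\Psi'\,d\sigma=0$. So, on $\mathcal C$, the measure $E$ is carried by the critical points of $\Psi$.

\emph{Step 2. Finite multiplicity.} Let $I$ be a bounded open interval and $J$ a Borel set. Suppose that $\sigma^{z,w}(d\lambda\times J)=\K^{z,w}d\lambda$ on $I$ for all $z,w$, with $\K$ independent of $\lambda$. Let $\mathcal E$ be the Hilbert space of functions on $\C_+$ with reproducing kernels $\K_z$, where $\la\K_z,\K_w\ra=\K^{z,w}$. The map
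$$\phi(L)E(I\times J)r_z\longmapsto\phi(\lambda)e^{-i\bar z\lambda}\K_z$$
extends to a unitary operator from $\Ran E(I\times J)$ onto $L^2(I,\mathcal E)$. So $\dim\mathcal E$ is the multiplicity of $L$ on this range. The preimage of $\phi\otimes e$ is the function $\check\phi e$, where $\check\phi(z)=\int e^{i\lambda z}\phi(\lambda)\,d\lambda$. Hence
\begin{equation}\label{bloch}
\|\check\phi\,e\|=\|\phi\|\,\|e\|_{\mathcal E},\qquad\phi\in C_c^\infty(I),\ e\in\mathcal E .
\end{equation}
Fix $\phi\neq0$. For $\|e\|_{\mathcal E}\le1$, both $x\check\phi e$ and $L(\check\phi e)$ are bounded in $L^2$. By Rellich's theorem and \eqref{bloch}, $\dim\mathcal E<\infty$.

This applies whenever $I\times J$ misses $\mathcal C$. Multiplicity is additive in $J$, so on such a rectangle $E$ is carried by finitely many horizontal segments. Each extends, with constant density, to a whole component of $\{\lambda:\Psi(\lambda)\ne\beta\}$. We call these extensions \emph{maximal segments}.

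Let $(\lambda_1,\lambda_2)$ be a component of $\{\Psi'\neq0\}$. The maximal segments with left endpoint in $(\lambda_1,\lambda']$, where $\lambda'<\lambda_2$, all cross one rectangle that misses $\mathcal C$. So left endpoints in $(\lambda_1,\lambda_2)$ can accumulate only at $\lambda_2$. Similarly, right endpoints can accumulate only at $\lambda_1$.

Call a real point \emph{regular} if, on some neighborhood, $\sigma^{z,w}(d\lambda\times\R)=\K^{z,w}d\lambda$ for all $z,w$, with $\K$ constant. Call it \emph{singular} otherwise. We have shown that singular points can accumulate only at critical points of $\Psi$.

\emph{Step 3. The sign of $Q_\zeta$.} Consider the kernel $\mathcal Q_\zeta^{z,w}=e^{i(\bar z-w)\zeta}Q_\zeta(r_z,r_w)$. By \eqref{Qf}, $Q[F](r_z,r_w)$ is the action on $F$ of the distribution $e^{-i(\bar z-w)\lambda}\partial_\lambda\sigma(\cdot\times\R)$. Hence $\mathcal Q_\zeta$ continues analytically to the regular points. Near an isolated singular point $a$,
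\begin{equation}\label{pole}
\mathcal Q_\zeta=\frac{\mathcal A}{(a-\zeta)^2}+\frac{\K_+-\K_-}{a-\zeta}+\text{holomorphic},
\end{equation}
where $\K_-,\K_+\geq0$ are the densities to the left and right of $a$, and $\mathcal A\ge0$ is the atom at $a$.

By Lemma \ref{rank}, $\mathcal Q_\zeta$ has rank at most one. We claim that it is nonzero at every nonreal or regular $\zeta$. Choose a smooth complex function $F$ without zeros, equal to $(\lambda-\zeta)^{-1}$ outside a compact interval of regular points. Then $Q[F]=Q_\zeta$ on the span of the $r_z$, which is a core for $X^*$.

Let $M=(F'/F)(L)$. For $y>\|M\|$ there is $f\ne0$ with $f=r_z-i(x-\bar z)^{-1}Mf$, so that $X^*f=\bar zf-iMf$. Then
$$Q[F](f,g)=-i\la F(L)f,(X^*-z)g\ra .$$
This does not vanish identically, since $X^*-z$ is onto and $F(L)$ is injective. The claim follows. In particular, on each interval of regular points the Hermitian kernel $\mathcal Q_\zeta$ has a constant sign.

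\emph{Step 4. Bands and gaps.} Call a maximal interval of regular points a \emph{gap} if $\K=0$ and $\mathcal Q\ge0$ on it. Call it a \emph{band} if $\K$ has rank one and $\mathcal Q\le0$ on it. The interval below the spectrum is a gap. Let $a$ be an isolated singular point with a gap or a band on its left.

Suppose first that $\mathcal A=0$. By \eqref{pole}, $\K_+-\K_-$ has rank one, it has the sign of $\mathcal Q$ on the left, and $\mathcal Q$ changes sign at $a$. So a gap is followed by a band. After a band, $\K_+=\alpha\K_-$ with $0\le\alpha<1$. If $\alpha>0$, the two spaces $\mathcal E$ consist of the same functions with different norms. This contradicts \eqref{bloch}, whose left-hand side is invariant under translation of $\phi$. So a band is followed by a gap.

Suppose next that $\mathcal A\ne0$. Then $\mathcal Q\ge0$ on both sides of $a$, so $\K_-=0$. The kernel $\mathcal A$ has rank one: $\mathcal A^{z,w}=\overline{e(z)}e(w)$, where $e^{iaz}e(z)$ is an eigenfunction of $L$. The coefficient of $(a-\zeta)^{-3}$ in the $2\times2$ minors of \eqref{pole} shows that $\K_+$ vanishes on the null space of $\mathcal A$. So $\K_+=\alpha\mathcal A$ with $\alpha\geq0$. If $\alpha>0$, then \eqref{bloch} makes $\|\check\phi(\cdot-x_0)e\|$ a positive constant independent of $x_0$, although $e\in L^2(\R)$. Thus $a$ lies between two gaps.

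If $[a,b]$ is the closure of a band, or a singular point, between two gaps, apply \eqref{transport} to $\Phi=\phi(\lambda)\beta$, with $\phi=1$ near $[a,b]$ and $\phi'$ supported in these gaps. We get $\Psi[a,b]=0$, so $[a,b]$ contains a critical point of $\Psi$.

Suppose that the singular points have an accumulation point, and let $a_*$ be the smallest one. The preceding analysis applies to the left of $a_*$. There, $L$ has multiplicity at most one, and there are only finitely many singular points. By Step 2, infinitely many maximal segments must end just to the right of $a_*$. They all cross $\lambda=a_*$, which contradicts the bound on the multiplicity.

Hence there are finitely many singular points. Since $L$ is unbounded, the last interval is a band. The spectrum of $L$ is therefore
$$[a_1,b_1]\cup\dots\cup[a_\nu,b_\nu]\cup[a_0,\infty),\qquad\text{with }\Psi[a_j,b_j]=0 .$$

\emph{Step 5. The profile.} The function $2\pi Q_\zeta(r_z,r_w)$ is now rational in $\zeta$, and it is equivalent to $-1/\zeta$ at infinity by \eqref{green}. So it equals $M^{z,w}(\zeta)/d(\zeta)$, with $M^{z,w}$ monic of degree $2\nu$. The kernel $M$ has rank one over $\C[\zeta]$. By Steps 3 and 4, its entries have no common zero. Unique factorization and Hermitian symmetry give
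$$M^{z,w}(\zeta)=\overline{p_z(\bar\zeta)}\,p_w(\zeta),\qquad p_z\text{ monic of degree }\nu .$$

By \eqref{pole}, the residues of $\mathcal Q_\zeta$ on $[a_j,b_j]$ add up to zero. With $h_z=e^{-i\lambda z}d_j^{-1/2}p_z$, this says that $(\overline{h_z}h_w)[a_j,b_j]=0$ for all $z,w$. If $a_j<b_j$, then $h_w(a_j)$ and $h_w(b_j)$ differ by a unimodular factor independent of $w$. If $a_j=b_j$, then $h_w'(a_j)=-ix_jh_w(a_j)$ with $x_j$ real. In both cases \eqref{BA} holds for some $x_j\in\R$.

Finally, \eqref{Qf} and \eqref{poisson} give
$$2\pi Q_\zeta(r_z,r_z)=-\zeta^{-1}+u(z)\,\zeta^{-2}+o(\zeta^{-2}),\qquad\zeta\to-\infty .$$
Comparing with $|p_z|^2/d$ and letting $y\to0$, we obtain \eqref{profile}. This completes the proof of Theorem \ref{tw}. \qed

\section{Appendix}
The following construction uses the regularized flows of \cite{KLV}.

\begin{lemma}\label{exist}
For every $u_0\in H^\infty$, equation \eqref{BOn} has a solution in $C^1(\R,H^\infty)$ with $u(0)=u_0$.
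\end{lemma}
\begin{proof}
By partial fractions, the Hamiltonian
$$H_\kappa=\Big\la L_u^n\prod_{j=1}^{n+1}\Big(1+\frac{L_u}{j\kappa}\Big)^{-1}\Pi u,\Pi u\Big\ra$$
is a linear combination of the $\mathcal H_{j\kappa}$, with coefficients $O(\kappa^{n+1})$. The resolvent gains one derivative. So $\partial_x\nabla H_\kappa$ is a locally Lipschitz vector field on $\{u\in H^r:\|u\|<c\sqrt\kappa\}$, for a small $c>0$ and each integer $r\ge1$.

The functionals $\mathcal H_\lambda$ Poisson commute \cite{KLV}. The flow of $H_\kappa$ therefore conserves the spectral measure of $L_u$ associated with $\Pi u$, and hence $\|u\|$ and $\|L_u^r\Pi u\|$. By the Gagliardo--Nirenberg inequality, these two quantities control $\|u\|_{H^r}$. So the solutions with datum $u_0$ are global and bounded in $H^\infty$, uniformly in $t$ and in large $\kappa$.

By \eqref{expansion}, $\nabla H_\kappa-\nabla E_n=O(1/\kappa)$ on bounded subsets of $H^\infty$. Ascoli's theorem gives a limit as $\kappa\to\infty$ that is bounded in $H^\infty$ and solves \eqref{BOn}. The equation then gives the regularity in time.
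\end{proof}

\end{document}
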